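\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newenvironment{claim}[1]{\par\smallskip\noindent\emph{#1.}\ }{\par\smallskip}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Thin Herman rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F50; Secondary 37F10, 30C62}
\keywords{Herman rings, Herman curves, a priori bounds, associated circle maps}

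\begin{abstract}
Suppose that $f$ is a rational map with an invariant Herman ring whose rotation number is of bounded type. We show that the closed ring is the image of a round annulus under a quasiconformal map of the sphere, with dilatation depending only on the degree of $f$ and the type of the rotation number. The bound does not depend on the modulus of the ring. Such a bound was previously obtained by Lim for rings of the simplest configuration.

We deduce that, in any convergent sequence of rational maps, rings of uniformly bounded type whose moduli tend to zero accumulate only on invariant quasicircles that are critical on both sides. These curves neither lie in a rotation domain nor are boundary components of one, in accordance with a conjecture of Lim.

The proof uses Riemann maps to associate a circle map to each side of an invariant curve.
\end{abstract}
\maketitle

\section{Introduction}

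Let $f$ be a rational map of degree $d\geq2$. A Jordan curve $\gamma\subset\Ch$ is a \emph{rotation curve} of $f$, with irrational \emph{rotation number} $\theta$, if there is a homeomorphism $\Phi\colon S^1\to\gamma$ such that
\[
f(\Phi(\zeta))=\Phi(e^{2\pi i\theta}\zeta),\quad\text{for }\zeta\in S^1 .
\]
We call $\gamma$ \emph{$Q$-quasiconformal} if $\Phi$ extends to a $Q$-quasiconformal homeomorphism of $\Ch$, and \emph{quasiconformal} if this holds for some $Q$. The number $\theta$ has \emph{type at most $\beta$} if all entries of its continued fraction are at most $\beta$, and has \emph{bounded type} if this holds for some $\beta$. Our main result is the following.

\begin{theorem}\label{theo:main}
For all $d\geq2$ and $\beta\geq1$ there is $Q=Q(d,\beta)$ with the following property. If $\gamma$ is a quasiconformal rotation curve of a rational map of degree $d$, with rotation number of type at most $\beta$, then $\gamma$ is $Q$-quasiconformal.
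\end{theorem}

\begin{remarks}\mbox{}
\begin{enumerate}[(a)]
\item The analytic invariant curves in a Siegel disc or a Herman ring are quasiconformal. By a theorem of Petersen \cite{Pet04}, so is any rotation curve of bounded type that is a quasicircle and contains a critical point.
\item We use the hypothesis that $\gamma$ is quasiconformal only qualitatively. We do not know whether it can be omitted.
\item For a curve of period $p$, the theorem applies to $f^p$.
\end{enumerate}
\end{remarks}

For curves in Siegel discs, bounds of this kind have a long history. Quadratic polynomials were treated by the surgery of Douady and Ghys \cite{Dou87}, which rests on the work of Herman and \'Swi\k{a}tek on circle maps. Zakeri \cite{Zak99} treated cubic polynomials, Shishikura all polynomials, and Zhang \cite{Zha11} all rational maps. Shishikura's surgery \cite{Shi87} converts a Herman ring into a Siegel disc. Together with Zhang's theorem, it shows that each boundary component of a ring of bounded type is a quasicircle containing a critical point; see \cite[Section~2.1]{Lim}. However, the resulting bound deteriorates as the modulus of the ring tends to zero.

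Lim \cite{Lim} removed the dependence on the modulus for one class of maps. These have degree $d_0+d_\infty-1$, the ring separates two super-attracting fixed points of local degrees $d_0$ and $d_\infty$, and all other critical points lie on the boundary of the ring. Theorem~\ref{theo:main} allows us to dispense with all of these assumptions.

\begin{theorem}\label{theo:rings}
Suppose that $f$ is a rational map of degree $d$, and that $W$ is an invariant Herman ring of $f$ whose rotation number $\theta$ has type at most $\beta$. Then there are $R>1$ and a $Q(d,\beta)$-quasiconformal map $\Phi\colon\Ch\to\Ch$ that takes $\{1/R<|\zeta|<R\}$ conformally onto $W$, and conjugates the rotation by $\theta$ on the closed annulus to $f|_{\overline W}$.
\end{theorem}

Lim used his bounds to construct rotation curves that do not come from rotation domains, as limits of rings in his class. He conjectured \cite[Section~1.2]{Lim} that every limit of degenerating Herman rings of bounded type is a curve of this kind. We say that a rotation curve $\gamma$ is \emph{critical on both sides} if each component of $\Ch\setminus\gamma$ contains points, arbitrarily close to $\gamma$, that $f$ maps into the other component.

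\begin{theorem}\label{theo:limits}
Suppose that $f_n\to f$ in the space of rational maps of degree $d$. Suppose also that $W_n$ is an invariant Herman ring of $f_n$, with rotation number $\theta_n$ of type at most $\beta$, and that $\operatorname{mod}W_n\to0$. Then, along a subsequence, $\overline{W_n}$ converges in the Hausdorff metric to a $Q(d,\beta)$-quasiconformal rotation curve $\gamma$ of $f$, with rotation number $\lim\theta_n$.

The curve $\gamma$ is critical on both sides. In particular, it is not contained in a rotation domain of $f$, and is not a boundary component of one.
\end{theorem}

\begin{remark}
Lim's definition of a \emph{Herman curve} asks that $\gamma$ is not contained in the closure of any rotation domain. Theorem~\ref{theo:limits} gives this for all rotation domains that are bounded by Jordan curves. These include all those of bounded type, and conjecturally all rotation domains of rational maps. We do not exclude that $\gamma$ is a proper subset of a boundary component that is not a Jordan curve.
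\end{remark}

We use a construction similar to one studied by Evdoridou, Rempe and Sixsmith \cite{ERS}. They transfer a restriction of an entire function to the unit disc by Riemann maps, and use the singular values to locate the singularities of this \emph{associated} map. Over the region beyond the singular values the map is a covering, and so it continues across the circle by reflection. We associate such a map to each side of $\gamma$. In our setting, the influence of a critical value on an arc is measured by harmonic measure.

The proof of Theorem~\ref{theo:main} has two parts. In Section~\ref{S.slit} we show that, if $\gamma$ is very degenerate, then the degeneration cannot be concentrated on a relatively short arc. The strategy is that of Dudko and Lyubich \cite{DL22} and Lim \cite{Lim}, which relies on the Quasi-Additivity Law and Covering Lemma of Kahn and Lyubich \cite{KL09}. We replace these two results by a count of Whitney discs, which works wherever the critical values lie. We also borrow the summation along an orbit from \'Swi\k{a}tek's cross-ratio inequality \cite{Swi88}, and the method of shrinking neighbourhoods from \cite{Prz98}.

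In Section~\ref{S.circle} we show that the \emph{sum} of the degenerations on many scales is bounded by the degeneration on one smaller scale. This is the main new step. It plays the role of the loss of horizontal width in \cite{Kah06,Lim}, and its use of the injectivity of $f$ on $\gamma$ is in the spirit of the intersection argument of Pilgrim and Tan \cite{PT98}. It requires no information about the geometry on either side of $\gamma$. This distinguishes our setting from that of the recent bounds for Siegel discs in \cite{DLL25,DLZ26}, where the map is a rotation on one side.

\section{The geometry of a rotation curve}\label{S.geometry}

Until the end of Section~\ref{S.main}, we fix $f$, $\gamma$ and $\theta$ as in Theorem~\ref{theo:main}. The letters $C$ and $c$ denote positive constants that depend only on $d$ and $\beta$, and may change from line to line. Any further dependence is shown, as in $C(\tau)$.

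We identify $\gamma$ with $\R/\Z$ in such a way that $f(x)=x+\theta$. The length $|I|$ of an arc and the distance $\|x-y\|$ refer to this coordinate. For a point $x$ and a subset $S$ of $\gamma$ we write
\[
x_n:=x+n\theta,\qquad S_n:=S+n\theta,\qquad S^c:=\gamma\setminus S .
\]
If $I$ is a closed arc and $\lambda|I|<1$, then $\lambda I$ is the concentric open arc of length $\lambda|I|$. We use the following standard properties of numbers of bounded type.
\begin{enumerate}[(I)]
\item Every arc $I$ contains a point $n\theta$ with $1\leq n\leq C/|I|$.\label{dense}
\item For every arc $T$, no point lies in more than $C(1+n|T|)$ of the arcs $T_0,\dots,T_n$.\label{mult}
\end{enumerate}

Let $E^\pm$ be the components of $\Ch\setminus\gamma$, and let $\psi^\pm\colon\D\to E^\pm$ be Riemann maps, extended to the boundary. The \emph{Liouville measure} $\Li^\pm$ on $\gamma\times\gamma$ is the image under $\psi^\pm\times\psi^\pm$ of $|d\xi|\,|d\eta|/|\xi-\eta|^2$. It does not depend on the choice of $\psi^\pm$, and is given by the same formula if $\D$ is replaced by a half-plane. The measure of a product of two disjoint arcs is the logarithm of a cross-ratio. In particular, if $\gamma$ is divided into four consecutive arcs $I,I',J,J'$, then
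\begin{equation}\label{eq:ptolemy}
e^{-\Li^\pm(I\times J)}+e^{-\Li^\pm(I'\times J')}=1 .
\end{equation}
Set $\Li:=\Li^++\Li^-$, and define
\[
\mu(\delta):=\sup_{|I|=\delta}\Li\bigl(\{(x,y)\colon x\in I,\ \|x-y\|\geq\delta\}\bigr),\qquad
K:=1+\sup_{0<\delta\leq1/2}\mu(\delta).
\]

\begin{lemma}\label{lem:K}
The number $K$ is finite, and $\gamma$ is $Q$-quasiconformal for some $Q$ that depends only on $K$.
\end{lemma}
\begin{proof}
Let $h^\pm\colon\R/\Z\to\partial\D$ be the inverse of $\psi^\pm$ on $\gamma$. We may assume that the points $0,1/3,2/3$ have equally spaced images. If $\xi_1,\dots,\xi_4$ are the images of the endpoints of $I$ and $3I$, in order, then
\[
\Li^\pm(I\times(3I)^c)=\log\left(1+\frac{|\xi_2-\xi_3|\,|\xi_1-\xi_4|}{|\xi_1-\xi_2|\,|\xi_3-\xi_4|}\right).
\]
Since $\gamma$ is quasiconformal, $h^\pm$ is quasisymmetric, and so these numbers are bounded. On dividing an arc of length $\delta$ into halves, we see that $K<\infty$.

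Conversely, the displayed quantity is at most $K$. When $|I|\leq1/9$ we have $|\xi_3-\xi_4|\leq C|\xi_1-\xi_4|$, so $|\xi_2-\xi_3|\leq Ce^K|\xi_1-\xi_2|$, and similarly with the order reversed. Thus $h^\pm$ is quasisymmetric with a constant that depends only on $K$. Extend $h^+$ and $h^-$ quasiconformally to the two sides of $S^1$, and compose with $\psi^+$ and $\psi^-$. This gives the required extension of $\Phi$.
\end{proof}

Our task is therefore to bound $K$. We need a second way of measuring degeneration, which sees both sides of $\gamma$ at once. If $T$ is an open arc with $|T|<1$, then the \emph{slit domain} $\Omega_T:=\Ch\setminus T^c$ is simply connected. We equip it with the hyperbolic metric of curvature $-1$. Let $\varrho_T$ be the corresponding pseudo-hyperbolic distance, set $\varrho_T(x,z):=1$ when $z\notin\Omega_T$, and write
\[
\D_T(x,t):=\{z\colon\varrho_T(x,z)<t\}.
\]
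A subset of $\Omega_T$ is \emph{separated} if its points have pairwise hyperbolic distance at least $1$. For $S\subset T$, let $H(S,T)$ be the largest cardinality of a separated subset of $S$. Replacing $1$ by another constant changes this number by a bounded factor.

Finally, $\omega(z,\cdot)$ denotes harmonic measure in the component of $\Ch\setminus\gamma$ containing $z$, or the unit mass at $z$ if $z\in\gamma$. The function $\omega(\cdot,T)$ is continuous and superharmonic in $\Omega_T$. Since $T$ joins each of its points to $\partial\Omega_T$, Beurling's projection theorem \cite[Chapter~3]{Ahl73} gives
\begin{equation}\label{eq:beurling}
1-\varrho_T(x,z)\leq\pi\,\omega(z,T),\quad\text{for }x\in T,\ z\in\Ch .
\end{equation}

\begin{lemma}\label{lem:compare}
Let $I$ be a closed arc.
\begin{enumerate}[(a)]
\item If $I\subset T$, then $\Li(I\times T^c)\leq C\,H(I,T)$.\label{LH}
\item If $|I|\leq1/4$, then $H(I,3I)\leq CK$.\label{HK}
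\end{enumerate}
\end{lemma}
\begin{proof}
We use the Douglas formula \cite[Chapter~2]{Ahl73}: if $u$ is continuous on $\overline{E^\pm}$ and has finite Dirichlet integral, then
\begin{equation}\label{eq:douglas}
\iint|u(x)-u(y)|^2\,d\Li^\pm\leq2\pi\int_{E^\pm}|\nabla u|^2,
\end{equation}
with equality when $u$ is harmonic.

For \ref{LH}, choose a maximal separated subset of $I$. For each of its points, take the standard radial function that equals $1$ within hyperbolic distance $1$ and vanishes beyond distance $2$. The maximum of these functions equals $1$ on $I$, vanishes on $T^c$, and has Dirichlet integral at most $C\,H(I,T)$. Now apply \eqref{eq:douglas}.

For \ref{HK}, let $u$ be equal to $1$ on $I$, equal to $0$ outside $3I$, and linear in between. Consider the pairs $(x,y)$ with $x\in3I$. Those with $\|x-y\|>|I|$ have $\Li$-measure at most $CK$. Those with $2^{-i-1}|I|<\|x-y\|\leq2^{-i}|I|$ have measure at most $C2^iK$, and satisfy $|u(x)-u(y)|\leq2^{-i}$. So the harmonic extension of $u$ to $E^+\cup E^-$ has Dirichlet integral at most $CK$. Since $\gamma$ is a quasicircle, this extension belongs to the Sobolev space $W^{1,2}(\Ch)$. It is continuous and vanishes on $\partial\Omega_{3I}$. The bottom of the spectrum of the hyperbolic plane is $1/4$, and hence
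\[
\int_{\Omega_{3I}}|\nabla u|^2+\int_{\Omega_{3I}}u^2\,dA_{\mathrm{hyp}}\leq5\int_{\Omega_{3I}}|\nabla u|^2\leq CK .
\]
Take a separated subset of $I$ with at least two points. The hyperbolic discs of radius $1/2$ around these points are disjoint. Each concentric circle in such a disc meets $I$, so on this circle either $u\geq1/2$ or $u$ oscillates by at least $1/2$. Thus each disc contributes at least $c$ to the left-hand side, and the result follows.
\end{proof}

\section{Pulling back slit domains}\label{S.slit}

This section is devoted to the following estimate.

\begin{proposition}\label{prop:atoms}
For every $\eps>0$ there is $\lambda=\lambda(\eps,d,\beta)\geq3$ such that
\[
\Li(I\times(\lambda I)^c)\leq\eps K+C(\eps),\quad\text{whenever }\lambda|I|\leq3/4 .
\]
\end{proposition}

Let $P$ be the set of critical values of $f$, and define a measure on $\gamma$ by
\[
\nu:=\sum_{v\in P}\omega(v,\cdot).
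\]
Its total mass is at most $2d-2$. Suppose that $T$ is an open arc with $\nu(T)<1$. Then
\[
O_T:=\{z\in\Omega_T\colon\omega(z,T)>\nu(T)\}
\]
consists of $T$ and two lens-shaped domains attached along $T$. It is simply connected and contains no critical value. Hence
\begin{equation}\label{eq:lens}
\text{$f^{-1}$ has a branch on $O_T$ that agrees with $x\mapsto x-\theta$ on $T$.}
\end{equation}
Observe also that $f^{-1}(\Omega_{T_1})\subset\Omega_T$, because $f(T^c)=T_1^c$.

\begin{lemma}\label{lem:step}
Let $T$ be an open arc with $|T|<1$, and let $x,y\in T$ and $S\subset T$.
\begin{enumerate}[(a)]
\item If $t:=1-\sum_{v\in P}(1-\varrho_{T_1}(x_1,v))>0$, then $f^{-1}$ has a branch $g$ on $\D_{T_1}(x_1,t)$ with $g(x_1)=x$ and $t\,\varrho_T(x,g(z))\leq\varrho_{T_1}(x_1,z)$.\label{branch}
\item We have $(1-\pi\nu(T_1))\,\varrho_T(x,y)\leq\varrho_{T_1}(x_1,y_1)$.\label{lip}
\item We have $H(S,T)\leq C\,H(S_1,T_1)$.\label{crit}
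\end{enumerate}
\end{lemma}
\begin{proof}
The disc in \ref{branch} contains no critical value. So $g$ exists, and the inequality is the Schwarz lemma.

For \ref{lip}, set $t:=1-\pi\nu(T_1)$. We may assume that $\varrho_{T_1}(x_1,y_1)<t$. By \eqref{eq:beurling} we have $\D_{T_1}(x_1,t)\subset O_{T_1}$, and we apply the Schwarz lemma to the branch in \eqref{eq:lens}.

For \ref{crit}, let $w\in\Omega_{T_1}$, and let $a^1,\dots,a^d$ be its preimages, with multiplicity. The Green function of $\Omega_{T_1}$ with pole $w$ pulls back to the sum of the Green functions of $f^{-1}(\Omega_{T_1})$ with poles $a^i$. These are at most the Green functions of $\Omega_T$, so
\[
\varrho_{T_1}(w,f(z))\geq\prod_{i=1}^d\varrho_T(a^i,z).
\]
Hence the preimage of $\D_{T_1}(w,1/2)$ is covered by the $d$ discs $\D_T(a^i,2^{-1/d})$. Since $S_1$ is covered by $H(S_1,T_1)$ discs of the former kind, the result follows.
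\end{proof}

We now iterate. The point of part \ref{good} below is that the size of the disc does not depend on $\tau$.

\begin{lemma}\label{lem:iterate}
Let $T$ be an open arc with $|T|<1$, and suppose that $n|T|\leq\tau$.
\begin{enumerate}[(a)]
\item If $S\subset T$, then $H(S,T)\leq C(\tau)H(S_n,T_n)$.\label{crude}
\item Let $X\subset T$ be a separated set of $M\geq2$ points. Then, for all but $C(\tau)\log M$ points $x\in X$, there is a branch $g$ of $f^{-n}$ on $\D_{T_n}(x_n,1/2)$ with\label{good}
\[
g(x_n)=x\quad\text{and}\quad\varrho_T(x,g(z))\leq2\varrho_{T_n}(x_n,z).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \ref{mult}, we have $\sum_{k=1}^n\nu(T_k)\leq C(\tau)$. So $\{1,\dots,n\}$ can be divided into at most $C(\tau)$ blocks of consecutive integers, each of which either is a singleton or satisfies $\pi\sum\nu(T_k)\leq1/2$. Pulling back over a block of the second kind at most doubles pseudo-hyperbolic distances between points of the arc, by Lemma~\ref{lem:step}\ref{lip}. For the singletons we use Lemma~\ref{lem:step}\ref{crit}. This proves \ref{crude}.

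For $1\leq k\leq n$, consider the function
\[
u_k(z):=\sum_{x\in X}\min\{1,-\log\varrho_{T_k}(x_k,z)\}.
\]
By \ref{crude}, a hyperbolic disc of radius $r$ in $\Omega_{T_k}$ contains at most $C(\tau)e^r$ points of $X_k$. A point at distance $r$ from $z$ contributes at most $Ce^{-r}$ to $u_k(z)$. Summing separately over $r\leq\log M$ and $r>\log M$, we obtain $u_k\leq C(\tau)\log M$.

Outside the closures of the discs $\D_{T_k}(x_k,1/e)$, the function $u_k$ is harmonic, and it tends to zero at $\partial\Omega_{T_k}$. On these discs we have $\omega(\cdot,T_k)\geq c$, by \eqref{eq:beurling}. The maximum principle gives $u_k\leq C(\tau)\log M\cdot\omega(\cdot,T_k)$, and therefore
\[
\sum_{x\in X}\ \sum_{k=1}^n\ \sum_{v\in P}\bigl(1-\varrho_{T_k}(x_k,v)\bigr)\leq C(\tau)\log M\sum_{k=1}^n\nu(T_k)\leq C(\tau)\log M .
\]
So the inner double sum is at most $1/2$ for all but $C(\tau)\log M$ points $x$. For such a point, the $n$ numbers $t$ from Lemma~\ref{lem:step}\ref{branch} have product at least $1/2$. The corresponding branches can then be composed on $\D_{T_n}(x_n,1/2)$, and this proves \ref{good}.
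\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:atoms}]
Let $N$ be a large integer, and set $\lambda:=C_0N$, where $C_0=C_0(\beta)$ is chosen below. Write $T:=\lambda I$, and let $X\subset I$ be a subset with $M:=H(I,T)$ points that is separated in $\Omega_T$. By Lemma~\ref{lem:compare}\ref{LH}, it suffices to show that
\begin{equation}\label{eq:goal}
M\leq CK/\sqrt N+C(N).
\end{equation}

Let $A$ be the closed arc of length $|T|/10$ concentric with $I$. By \ref{dense}, there are positive integers $n_1,\dots,n_N\leq CN/|T|$ such that the points $n_j\theta$ lie within $|T|/40$ of $0$, and have pairwise distance at least $|T|/(100N)$. Set $I^j:=I_{n_j}$ and $T^j:=T_{n_j}$. If $C_0$ is large enough, then the arcs $3I^j$ are pairwise disjoint, and
\[
I^j\subset A,\qquad3I^j\subset3A\subset T^j,\qquad n_j|3I|\leq1 .
\]
Call a pair $(x,j)$, where $x\in X$, \emph{good} if the conclusion of Lemma~\ref{lem:iterate}\ref{good} holds for $x$ with $n=n_j$. In proving \eqref{eq:goal} we may assume that $M$ is large in terms of $N$. Then there are at least $NM/2$ good pairs.

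Choose a coordinate on $\Ch$ in which $\infty\in(3A)^c$. Let $J$ be one of the arcs $A,I^1,\dots,I^N$. Among the Euclidean discs with centre $y\in J$ and radius $\dist(y,(3J)^c)/100$, choose a maximal family $\W(J)$ for which the concentric discs $\frac13D$ are disjoint. Then $\W(J)$ covers $J$, and the discs $6D$ have bounded overlap. By Koebe's theorem the centres have pairwise hyperbolic distance at least $c$ in $\Omega_{3J}$. So Lemma~\ref{lem:compare}\ref{HK} gives
\begin{equation}\label{eq:whitney}
\#\W(J)\leq CK .
\end{equation}
Note that a disc of $\W(I^j)$ cannot meet a disc of $\W(I^{j'})$ when $j\neq j'$.

Fix $D\in\W(A)$, of radius $\rho$. Let $s(D)$ be the number of good pairs $(x,j)$ with $x_{n_j}\in D$. For such a pair we have $3D\subset\D_{T^j}(x_{n_j},1/20)$, since $\Omega_{3A}\subset\Omega_{T^j}$. Hence the branch $g$ of $f^{-n_j}$ maps $3D$ into the hyperbolic disc of radius $1/4$ around $x$ in $\Omega_T$.

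The \emph{strand} of $(x,j)$ is the component of $I^j\cap\overline{2D}$ that contains $x_{n_j}$. On the strand, $g$ agrees with the rotation by $-n_j\theta$, by uniqueness of lifts. As $M\geq2$, the strand cannot be all of $I^j$. So it reaches $\partial(2D)$, and has Euclidean diameter at least $\rho$.

\begin{claim}{Claim 1}
Each disc $D'\in\W(I^j)$ meets the strands of at most $C$ of these $s(D)$ pairs.
\end{claim}
\begin{proof}
Only pairs with index $j$ are involved. For each pair whose strand meets $D'$, choose a point of intersection and rotate it by $-n_j\theta$. The resulting points have pairwise distance at least $1/2$ in $\Omega_T$, and hence also in the smaller domain $\Omega_{3I}$. They belong to $S:=(D'\cap I^j)-n_j\theta$. Since $D'$ has bounded diameter in $\Omega_{3I^j}$, Lemma~\ref{lem:iterate}\ref{crude}, applied to $3I$ with $\tau=1$, shows that $H(S,3I)\leq C$.
\end{proof}

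Let $\mathcal N(D)$ consist of the discs in $\bigcup_j\W(I^j)$ that meet $\overline{2D}$.

\begin{claim}{Claim 2}
The discs of $\mathcal N(D)$ are contained in $6D$, and $s(D)^2\leq C\,\#\mathcal N(D)$.
\end{claim}
\begin{proof}
Let $D'\in\mathcal N(D)$ have radius $\rho'$. Since $(3I^j)^c\supset(3A)^c$, we have $100\rho'\leq102\rho+\rho'$, which gives the first statement. Bounded overlap now implies that $\sum(\rho')^2\leq C\rho^2$, where the sum is over $\mathcal N(D)$. These discs cover all the strands, so by Claim~1 and the Cauchy--Schwarz inequality,
\[
s(D)\rho\leq C\sum\rho'\leq C\rho\sqrt{\#\mathcal N(D)}.\qedhere
\]
\end{proof}

Each disc $D'$ belongs to $\mathcal N(D)$ for boundedly many $D$. So Claim~2 and \eqref{eq:whitney} give $\sum_Ds(D)^2\leq CNK$. Hence
\[
\Bigl(\frac{NM}2\Bigr)^2\leq\Bigl(\sum_Ds(D)\Bigr)^2\leq\#\W(A)\sum_Ds(D)^2\leq CNK^2,
\]
and \eqref{eq:goal} follows.
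\end{proof}

\section{The associated circle maps}\label{S.circle}

For $0<s\leq1/2$, a \emph{box of size $s$} is a product $I\times J$ of closed arcs of length $s/20$ whose centres are at distance $s$. For $j\geq1$, let $b_j$ be the supremum of $\Li(I\times J)$ over all boxes of size $s\in(2^{-j-1},2^{-j}]$. Note that $b_j\leq K$. In this section we prove the following.

\begin{proposition}\label{prop:sum}
If $1\leq j_0\leq j_1$ and $0<\delta\leq2^{-j_1-2}$, then
\[
\sum_{j=j_0}^{j_1}b_j\leq C\mu(\delta)+C\,\frac{2^{-j_0}}{\delta}.
\]
\end{proposition}

It is enough to treat the two sides of $\gamma$ separately. So let $E$ be one of them, with Riemann map $\psi$ and Liouville measure $\Lambda$. Fix $\delta$, and define a finite measure on $\gamma$ by
\[
m(S):=\Lambda\bigl(\{(x,y)\colon x\in S,\ \|x-y\|\geq\delta\}\bigr).
\]
We first show that a single measure, of small total mass, controls both the growth of $m$ and the decay of $\Lambda$ under $f$.

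\begin{lemma}\label{lem:V}
There is a non-negative measure $V$ on $\gamma$, with $V(\gamma)\leq C\mu(\delta)$, that has the following property. If $A$ and $B$ are closed arcs of length less than $\delta$, at distance at least $\delta$ from each other, then
\begin{align}
m(A_1)&\leq m(A)+V(A),\label{eq:mV}\\
\Lambda(A_1\times B_1)&\geq\Lambda(A\times B)-V(A)-V(B).\label{eq:LV}
\end{align}
\end{lemma}
\begin{proof}
Identify $\partial\D$ with $\gamma$ using $\psi$. Set $U:=\psi^{-1}(E\cap f^{-1}(E))$, and consider the associated map
\[
g:=\psi^{-1}\circ f\circ\psi\colon U\to\D .
\]
Call $x\in\partial\D$ \emph{regular} if $f(x)\notin P$. Near such a point, $f$ is a homeomorphism that preserves $\gamma$ and each of its sides. So $U$ contains a one-s|ided neighbourhood of $x$, and $g$ extends conformally across the circle by reflection. On the circle, $g$ is the homeomorphism $x\mapsto x+\theta$.

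For the rest of this proof, all densities are taken with respect to arc length on $\partial\D$, and $\partial_n$ is the inward normal derivative. Let $G$ and $G_U$ be the Green functions of $\D$ and of the open set $U$. The density of $\Lambda$ is $L=\frac12\partial_{n_x}\partial_{n_y}G$. Let $L'$ be the density of the pull-back of $\Lambda$ under $g\times g$. For regular $x$ and $y$, define
\[
\kappa(x,y):=\tfrac12\,\partial_{n_x}\partial_{n_y}(G-G_U)(x,y).
\]
This function is continuous, including on the diagonal.

\begin{claim}{Claim 1}
The kernel $\kappa$ is non-negative and positive semi-definite, and $L'\geq L-\kappa$.
\end{claim}
\begin{proof}
The first property holds since $G\geq G_U$. For a smooth signed measure $\sigma$ with compact support in $U$, the energy $\iint G_U\,d\sigma\,d\sigma$ is the supremum of $2\int\varphi\,d\sigma-\frac1{2\pi}\int|\nabla\varphi|^2$ over $\varphi\in C_c^\infty(U)$. This supremum increases with the domain. So $G-G_U$ is positive semi-definite, and hence so is $\kappa$. Finally, $G(g(z),g(w))\geq G_U(z,w)$ by Lindel\"of's principle, and taking normal derivatives gives the last property.
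\end{proof}

Let $T^x:=(x-\delta,x+\delta)$ and $\eta(x):=\nu(T^x+\theta)$. Set $m'(S):=m(S_1)$, and write $m(x)$ and $m'(x)$ for the densities of $m$ and $m'$.

\begin{claim}{Claim 2}
If $\eta(x)\leq1/2$, then $T^x$ consists of regular points. Moreover, with finitely many exceptions $x$,
\[
\int_{T^x}\kappa(x,y)\,|dy|\leq(1+2\eta(x))\,m'(x)-m(x).
\]
\end{claim}
\begin{proof}
Write $T=T^x$ and $\eta=\eta(x)$. A critical value on $T_1$ would give $\eta\geq1$, and this proves the first statement. Omitting finitely many $x$, we may assume that the endpoints of $T$ are also regular. Let $w$ and $w_U$ be the harmonic measures of $T$ in $\D$ and in $U$, and let $w'$ be that of $T_1$ in $\D$. Then
\begin{gather*}
m(x)=-\pi\,\partial_nw(x),\qquad m'(x)=-\pi\,\partial_n(w'\circ g)(x),\\
\int_T\kappa(x,y)\,|dy|=\pi\,\partial_n(w-w_U)(x).
\end{gather*}
By \eqref{eq:lens}, $g$ has an inverse branch on the lens $\{w'>\eta\}$, with values in $U$, that takes $T_1$ to $T$. On this lens, $w_U\circ g^{-1}$ is positive and harmonic, with boundary value $1$ on $T_1$. Hence
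\[
w_U\circ g^{-1}\geq\frac{w'-\eta}{1-\eta}.
\]
Both sides equal $1$ on $T_1$, and so $-\pi\,\partial_nw_U(x)\leq m'(x)/(1-\eta)$. The claim follows.
\end{proof}

Now set $\tilde\eta(x):=\nu((x-2\delta,x+2\delta)+\theta)\geq\eta(x)$, and
\[
V:=m'-m+4\tilde\eta\cdot(m+m').
\]
Then \eqref{eq:mV} is clear. Where $\tilde\eta>1/2$ we have $V\geq m$. Where $\eta\leq1/2$, the density of $V$ is at least $\int_{T^x}\kappa(x,y)\,|dy|$ almost everywhere, by Claim~2. In particular, $V\geq0$. Since $f$ is a bijection of $\gamma$, we have $m'(\gamma)=m(\gamma)$. So, by Fubini's theorem,
\[
V(\gamma)=4\int\tilde\eta\,d(m+m')\leq8\,\nu(\gamma)\sup_{|I|=4\delta}m(I)\leq C\mu(\delta).
\]

It remains to prove \eqref{eq:LV}. If $\eta>1/2$ at some point of $A$, then $\tilde\eta>1/2$ on all of $A$. In this case $V(A)\geq m(A)\geq\Lambda(A\times B)$, and there is nothing to prove. The same applies to $B$. Otherwise, since $A\subset T^x$ for $x\in A$, we have $\iint_{A\times A}\kappa\leq V(A)$, and likewise for $B$. By Claim~1,
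\[
\Lambda(A\times B)-\Lambda(A_1\times B_1)\leq\iint_{A\times B}\kappa\leq\frac12\iint_{A\times A}\kappa+\frac12\iint_{B\times B}\kappa\leq V(A)+V(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
For each $j\in\{j_0,\dots,j_1\}$, choose any box $I^j\times J^j$ of size $s_j\in(2^{-j-1},2^{-j}]$, and set $w_j:=\Lambda(I^j\times J^j)$. It suffices to bound $\sum w_j$. We may ignore those $j$ with $w_j<3$.

Fix $j$, and omit it from the notation for the moment. We first find many small pairs of arcs in $I\times J$. Map $E$ conformally to a half-plane, in such a way that $I=[1,e^t]$ and $J=[-e^t,-1]$. Then $t\geq w$. For integers $1\leq i\leq t-2$, set
\[
A^i:=[e^i,e^{i+1}],\qquad B^i:=[-e^{i+1},-e^i].
\]
We have $\Lambda(A^i\times B^i)=\log\frac{(1+e)^2}{4e}>1/5$. Let $\hat A^i:=[e^{i-1},e^{i+2}]$, and let $\hat B^i$ be its mirror image. Call $(A^i,B^i)$ \emph{admissible} if $\hat A^i$ and $\hat B^i$ both have length less than $\delta$ as arcs of $\R/\Z$. There are at least $w-3-6|I|/\delta$ admissible pairs. For such a pair,
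\[
m(A^i)\leq\Lambda(A^i\times(\hat A^i)^c)\leq C,\quad\text{and similarly}\quad m(B^i)\leq C .
\]

Next we show that these pairs cannot persist under iteration. By \ref{dense}, there is $n\leq C/s$ with $n\theta\in[s/4,s/2]$. The arcs $I_n$ and $J_n$ then lie in different components of $\gamma\setminus(I\cup J)$. Since $w\geq3$, it follows from \eqref{eq:ptolemy} that
\[
\Lambda(I_n\times J_n)\leq-\log(1-e^{-3})<1/10 .
\]
So, by \eqref{eq:LV}, for every admissible pair $(A,B)$ there is a smallest $k^*$, with $0\leq k^*<n$, such that
\begin{equation}\label{eq:charge}
\sum_{k=0}^{k^*}\bigl(V(A_k)+V(B_k)\bigr)\geq1/10 .
\end{equation}
Call the pairs $(A_k,B_k)$, for $0\leq k\leq k^*$, \emph{live}. By Lemma~\ref{lem:V} and the minimality of $k^*$, each live pair satisfies
\begin{equation}\label{eq:live}
\Lambda(A_k\times B_k)\geq1/10,\qquad m(A_k)\leq C,\qquad m(B_k)\leq C .
\end{equation}

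We now consider the live pairs for all values of $j$ together, counted with multiplicity.

\begin{claim}{Claim}
Each point of $\gamma$ belongs to one of the arcs of at most $C$ live pairs.
\end{claim}
\begin{proof}
The products $A_k\times B_k$ have bounded overlap in $\gamma\times\gamma$. Indeed, $\|x-y\|$ determines $j$ up to boundedly many choices. For fixed $j$, there are boundedly many possible $k$, by \ref{mult}. For fixed $j$ and $k$, the products have disjoint interiors.

Suppose that $x\in A_k$ for $q$ live pairs. The union $Y$ of these arcs $A_k$ is already the union of two of them, so $m(Y)\leq C$ by \eqref{eq:live}. The corresponding products lie in $\{(x',y)\colon x'\in Y,\ \|x'-y\|\geq\delta\}$. Hence $q/10\leq C\,m(Y)\leq C$. The arcs $B_k$ are treated in the same way.
\end{proof}

Sum \eqref{eq:charge} over all admissible pairs. By the claim, their total number is at most $C\,V(\gamma)\leq C\mu(\delta)$. Therefore
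\[
\sum_{j=j_0}^{j_1}w_j\leq C\mu(\delta)+\sum_{j=j_0}^{j_1}\Bigl(3+\frac{6|I^j|}{\delta}\Bigr)\leq C\mu(\delta)+C\,\frac{2^{-j_0}}\delta.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{S.main}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
By Lemma~\ref{lem:K}, it is enough to show that $K\leq C$. Set $b_i:=0$ for $i\leq0$. Given $\eps>0$, let $\lambda$ be as in Proposition~\ref{prop:atoms}, and choose an integer $p=p(\eps,d,\beta)$ with $2^p\geq\lambda+1$. We claim that
\begin{equation}\label{eq:local}
\mu(\delta)\leq C\sum_{i=j-p}^jb_i+\eps K+C(\eps),\quad\text{for }j\geq1,\ 2^{-j-1}<\delta\leq2^{-j}.
\end{equation}
Indeed, let $|I|=\delta$, and consider the pairs $(x,y)$ with $x\in I$. For each $i\leq j$, those with $2^{-i-1}<\|x-y\|\leq2^{-i}$ can be covered by boundedly many boxes whose sizes lie in the same range. If there are any pairs with $\|x-y\|>2^{p-j}$, then $\lambda\delta<1/2$ and these pairs belong to $I\times(\lambda I)^c$. So \eqref{eq:local} follows from Proposition~\ref{prop:atoms}.

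Taking $\eps=1/2$ in \eqref{eq:local}, and using that $K$ is finite, we find $j_0\geq1$ such that
\begin{equation}\label{eq:j0}
K\leq C(1+b_{j_0}).
\end{equation}

Now let $\eps$ be small, and let $N$ be a large integer. Set $j_1:=j_0+2+N(p+1)$. By Proposition~\ref{prop:sum}, with $\delta=2^{-j_1-2}$,
\[
\sum_{i=j_0}^{j_1}b_i\leq CK+C(\eps,N).
\]
Hence there is $j$ with $j_0+2\leq j\leq j_1$ and $\sum_{i=j-p}^jb_i\leq CK/N+C(\eps,N)$. By \eqref{eq:local},
\[
\mu(2^{-j})\leq(C/N+\eps)K+C(\eps,N).
\]
We apply Proposition~\ref{prop:sum} again, this time to the single term $b_{j_0}$ and with $\delta=2^{-j}$. Together with \eqref{eq:j0}, this gives
\[
K\leq C(1/N+\eps)K+C(\eps,N).
\]
Choose $\eps$ and $N$, depending only on $d$ and $\beta$, so that the coefficient of $K$ on the right is at most $1/2$. Since $K$ is finite, the proof is complete.
\end{proof}

\section{Herman rings and their limits}

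Throughout this section, $Q=Q(d,\beta)$ is the constant from Theorem~\ref{theo:main}.

\begin{proof}[Proof of Theorem~\ref{theo:rings}]
Let $\phi\colon\{1/R<|\zeta|<R\}\to W$ be a conformal map that conjugates the rotation to $f$. For $1<r<R$, the images of the circles of radii $1/r$ and $r$ are analytic rotation curves. By Theorem~\ref{theo:main}, the restriction of $\phi$ to either circle has a $Q$-quasiconformal extension to $\Ch$. Use one of these extensions on $\{|\zeta|\leq1/r\}$, the other on $\{|\zeta|\geq r\}$, and $\phi$ in between. This defines a $Q$-quasiconformal homeomorphism $\Phi_r$ of $\Ch$.

These maps all agree on $S^1$, so they form a precompact family. Any limit $\Phi$ as $r\to R$ is a $Q$-quasiconformal extension of $\phi$. By continuity, it is a conjugacy on the closed annulus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:limits}]
Let $\Phi_n$ and $R_n$ be given by Theorem~\ref{theo:rings}; then $R_n\to1$. Passing to a subsequence, we may assume that $\theta_n\to\theta$, where $\theta$ has type at most $\beta$. By the convergence property of quasiconformal maps \cite{GM87}, we may also assume that one of the following holds.
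\begin{enumerate}[(i)]
\item The maps $\Phi_n$ converge uniformly to a $Q$-quasiconformal homeomorphism $\Phi$.\label{conv}
\item There are $a,b\in\Ch$ such that $\Phi_n\to a$ locally uniformly on $\Ch\setminus\{b\}$.\label{degen}
\end{enumerate}

Suppose that \ref{degen} holds. The relation $\Phi_n(e^{2\pi i\theta_n}\zeta)=f_n(\Phi_n(\zeta))$ on $S^1$ shows first that $f(a)=a$. It then shows that $\Phi_n\to a$ uniformly on $S^1$, even if $b\in S^1$. For large $n$, the curve $\Phi_n(S^1)$ bounds a Jordan domain $D_n$ close to $a$, and $f_n(D_n)$ is also close to $a$. As $f_n$ maps $\partial D_n$ homeomorphically to itself, the argument principle gives $f_n(D_n)=D_n$. So $D_n$ lies in the Fatou set of $f_n$. This is impossible, since $D_n$ contains a boundary component of $W_n$.

Thus \ref{conv} holds. It follows that $\gamma:=\Phi(S^1)$ is a $Q$-quasiconformal rotation curve of $f$ with rotation number $\theta$, and that $\overline{W_n}\to\gamma$.

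Set $E_n^+:=\Phi_n(\{|\zeta|>R_n\})$, $E^+:=\Phi(\{|\zeta|>1\})$ and $E^-:=\Phi(\D)$, where the first two sets include the image of $\infty$. The curve $\partial E_n^+$ contains a critical point $c_n$ of $f_n$; see \cite{Zha11,Shi87} and \cite[Section~2.1]{Lim}. Write $f_n(c_n)=\Phi_n(R_n\zeta_n)$ with $\zeta_n\in S^1$, and consider the arc $\alpha_n:=\Phi_n([0,R_n]\cdot\zeta_n)$.

At least two lifts of $\alpha_n$ start at $c_n$. Since $f_n$ is injective on $W_n$, one of them begins outside $W_n$. Apart from $c_n$, this lift cannot meet the invariant curve $\partial E_n^+$. So it is a continuum $X_n\subset\overline{E_n^+}$ with $c_n\in X_n$ and $f_n(X_n)=\alpha_n$.

Along a further subsequence we have $c_n\to c\in\gamma$ and $\zeta_n\to\zeta$, and $X_n$ converges to a continuum $X\subset\overline{E^+}$. Then $c\in X$ and
\[
f(X)=\Phi([0,1]\cdot\zeta)\subset E^-\cup\{f(c)\}.
\]
As $X$ is non-degenerate and $f^{-1}(f(c))$ is finite, there are points of $X$ arbitrarily close to $c$ that are mapped into $E^-$. These points do not lie on $\gamma$, so they belong to $E^+$. The same argument applies with the sides exchanged. Hence $\gamma$ is critical on both sides.

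Finally, suppose that $\gamma$ is contained in a rotation domain $W$, or is a boundary component of $W$. In the first case $f$ is injective near $\gamma$ and preserves its sides, which is a contradiction. In the second case, $W$ contains a one-sided neighbourhood of $\gamma$. We have shown that this neighbourhood contains points that change sides under $f$. It also contains points that do not, since $f$ preserves the sides near all but finitely many points of $\gamma$. So the Fatou component $f(W)$ meets both $E^+$ and $E^-$. This is impossible, because $\gamma$ lies in the Julia set.
\end{proof}

\end{document}
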